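# The Liouville Laplacian at criticality has singular continuous spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spectrum and the spectral type of the generator of the critical Liouville Brownian motion of Rhodes and Vargas. In a bounded domain, the spectrum is almost surely the half-line $[0,\infty)$, and it is purely singular continuous. In the whole plane, the spectrum is again $[0,\infty)$ and there is no eigenvalue. Previously it was known, by a theorem of Wong, that $0$ lies in the essential spectrum. We also show that the polar set of forbidden starting points cannot be removed from the construction of the process, because it contains a dense $G_\delta$.

**Key words or phrases:** critical Gaussian multiplicative chaos, Liouville Brownian motion, singular continuous spectrum, potential theory.

## 1 Introduction

### 1.1 Physics motivations

Two-dimensional gravity coupled to matter of central charge $c\le1$ is described by a random metric $e^{\gamma X(x)}dx^2$, where $X$ is a free field and $\gamma\le 2$. Diffusions and free particles on this surface are governed by its Laplacian, the generator of Liouville Brownian motion (LBM) [Be, GRV].

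For $\gamma<2$, the spectrum in a bounded domain resembles that of a smooth surface. It is discrete [AK, MRVZ], simple [Ca], and obeys a Weyl law [BW].

The value $c=1$ corresponds to $\gamma=2$. There Rhodes and Vargas [RV] constructed the diffusion, its semigroup, its resolvent and its Laplacian. Berestycki and Wong [BW] asked what becomes of the spectral picture in this case. Wong [W2, Theorem 1.7] proved that the spectrum is not discrete and that $0$ belongs to the essential spectrum. To our knowledge, nothing more was known about the positive part of the spectrum or about its type.

### 1.2 Strategy and results

We prove that the critical Laplacian of a bounded domain has spectrum $[0,\infty)$, no eigenvalue, and no absolutely continuous part (Theorem 2.1). We also show that the process cannot be started from a topologically generic point (Theorem 2.2).

Here is the heuristic picture. About $\sqrt N$ dyadic squares of side $2^{-N}$ have mass of order $1/N$. This is also the order of their capacity, so each of them traps a mode of energy of order $1$. The mode is coupled to the rest of the surface with strength $N^{-1/2}$. A given energy $E$ therefore resonates with about one trap each time $N$ doubles, hence with infinitely many traps.

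Section 3 makes this rigorous: almost surely, the eigenvalue equation at a fixed energy has no nonzero square integrable solution, even locally. Section 4 deduces that there is neither a gap nor an eigenvalue. Section 5 shows that the traps are nevertheless too weakly coupled to create absolutely continuous spectrum. Section 6 deals with starting points.

### 1.3 Discussion about the methods

Excluding eigenvalues through the divergence of solutions at almost every energy is the method of Simon and Wolff [SW]. For the role of resonances, see Aizenman and Warzel [AW]. Lemma 4.1 adapts the spectral averaging of Combes and Hislop [CH], and decoupling by trace class perturbations goes back to Simon and Spencer [SS]. Squares of large mass are found by combining the Seneta–Heyde norming with a tail estimate, as in [BKNSW, W2]. Lemma 2.4 is a variant of the moment computations of [RV].

The new ingredients are the construction of resonant squares (Proposition 3.2) and an adaptive three-scale cut (Proposition 5.2).

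## 2 Setup

### 2.1 The fields and the operator

The field $X$, defined on $D_0$, is one of the following.

* **(a)** The Dirichlet Gaussian free field (GFF) on a bounded simply connected domain $D_0$.
* **(b)** The star-scale invariant field on $D_0=\mathbb R^2$ with covariance $\int_0^\infty k(e^s(x-y))\,ds$. Here $k\ge0$ is smooth, radial, positive definite, supported in the unit disc, and $k(0)=1$.
* **(c)** The massive free field on $D_0=\mathbb R^2$.

Let $\mu$ be the critical measure. Up to a constant factor, it is the limit in probability of $\sqrt{\log(1/\epsilon)}\,\epsilon^2e^{2X_\epsilon}dx$, where $X_\epsilon$ is a mollification of $X$. It agrees with the derivative construction [DRSV2, JS, Po].

Let $D$ be a bounded subdomain of $D_0$. In cases (b) and (c) we also allow $D=\mathbb R^2$. Put $\mathcal E(u,v)=\frac12\int\nabla u\cdot\nabla v\,dx$. Sobolev functions are taken quasi-continuous.

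By [RV, Sections 3.3 and 4.2], $\mu$ charges no polar set and its additive functional $F$ along Brownian motion $B$ is strictly increasing. The critical LBM is $B$, killed at the exit time $\tau_D$ and time-changed by $F$. Its generator is $-H$, where $H$ is the operator on $L^2(D,\mu)$ associated with $\mathcal E$ [FOT, Section 6.2]. For bounded $D$ the form domain is $H^1_0(D)\cap L^2(\mu)$. We write $G_D$ for the Green function of $-\frac12\Delta$.

**Theorem 2.1.** *Almost surely:*

1. *the spectrum of $H$ is $[0,\infty)$;*
2. *$H$ has no eigenvalue;*
3. *if $D$ is bounded, $H$ has no absolutely continuous spectrum.*

*In a bounded domain the spectrum is thus purely singular continuous.*

The functional $F$ is defined for starting points outside a polar set. From any starting point $x$, the increments $F(]s,t])$ with $0<s<t<\tau_D$ still make sense and are finite. Set $F(]0,t])=\lim_{s\downarrow0}F(]s,t])$. Call $x$ a *trap* if, $\mathbb P_x$-almost surely, $F(]0,t])=\infty$ for all $t>0$.

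**Theorem 2.2.** *Almost surely, the set of traps is polar and contains a dense $G_\delta$ subset of $D$.*

### 2.2 Reduction to the star-scale invariant field

Let $M'$ be the derivative measure of the field (b).

**Lemma 2.3.**

1. *For each open $V\Subset D_0$, the laws of $\mu|_V$ and $M'|_V$ are equivalent.*
2. *For each $\varphi\in C_c^\infty(D_0)$, the laws of $e^\varphi\mu$ and $\mu$ are equivalent.*
3. *In case (a), $\mathbb E\big[\mu(\{\operatorname{dist}(\cdot,\partial D_0)\le r\})^{3/4}\big]\le Cr$.*

*Proof.* The measure is a local function of the field, and adding a continuous function $f$ multiplies it by $e^{2f}$. In all three cases $C_c^\infty(D_0)$ lies in the Cameron–Martin space; in case (b), the spectral density is at least $c/(1+|\xi|^2)$. This proves item 2. It also shows that adding an independent smooth function does not change the null sets of $X|_V$.

On test functions of mean zero, $\int_{-\infty}^0(k(e^s(x-y))-1)\,ds$ is the covariance of a smooth field. Adding it to the covariance (b) gives $-\log|x-y|$ plus a constant. So the field (b), plus an independent smooth field, is the whole-plane GFF modulo constants. By the Markov property, the same holds in $D_0$ for the field (a) plus an independent harmonic function. Adding an independent Gaussian constant to both gives equivalent laws.

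Case (c) reduces to case (a) in a large disc. This follows from the Markov property and the Feldman–Hájek theorem, since the Green operator of a disc is Hilbert–Schmidt. Item 1 follows.

For item 3, cover $D_0$ by Whitney discs $B_i=B(z_i,r_i)$ with $\operatorname{dist}(z_i,\partial D_0)=4r_i$, using $O(r^{-2})$ discs of radius in $[r,2r]$. The Markov property in $3B_i$ and scaling give
$$\mu(B_i)\le r_i^4\,e^{2\sup_{B_i}h_i}Z_i .$$
Here $h_i$ is harmonic, and its variance on $2B_i$ is bounded by Koebe's theorem. The $Z_i$ are identically distributed, independent of $h_i$, and have moments of all orders below $1$ [DRSV2]. Hence $\mathbb E[\mu(B_i)^{3/4}]\le Cr_i^3$, and we sum over $i$. ∎

### 2.3 Notations and known results

A square of *level* $n$ is a half-open dyadic square of side $2^{-n}$. Its centre is denoted by $x_Q$. Two squares of level $n$ are *partners*, written $Q\sim Q'$, if they do not touch but their parents do. Distances between their points then lie in $[2^{-n},6\cdot2^{-n}]$. The products $Q\times Q'$ of partners partition the complement of the diagonal.

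Let $X_t$ be the martingale approximation of the field (b), with covariance $\int_0^tk(e^s(x-y))\,ds$. Put $R_t=2t-X_t$ and
$$f^\beta_t=(\beta+R_t)\,\mathbf 1_{\{\min_{s\le t}R_s>-\beta\}}\,e^{2t-2R_t}.$$
An integer index $n$ always stands for the time $t_n=n\log2$. We write $\mathcal F_n$ for the past at that time and $w_n=e^{-2R_n}$. Fix a large box $\Lambda=[-2^m,2^m)^2$, and let $\Omega_\beta=\{\inf_{t\ge0,\,x\in\Lambda}R_t(x)>-\beta\}$. We use the following facts.

* **(F1)** [DRSV1] We have $\mathbb P(\Omega_\beta)\to1$ as $\beta\to\infty$. On $\Lambda$, the measures $f_t^\beta dx$ form a uniformly integrable martingale. Its limit $\nu$ has no atoms, and $\nu=M'|_\Lambda$ on $\Omega_\beta$. Under the weight $f_t^\beta(x)/\beta$, the process $\beta+R_\cdot(x)$ is a three-dimensional Bessel process.
* **(F2)** [DRSV1] We have $M'=w_n\widetilde M_n$, where $\widetilde M_n$ is independent of $\mathcal F_n$ and has the law of $M'(2^n\,\cdot)$. The *fine field* $(X_t-X_n)_{t\ge t_n}$ has independent restrictions to sets at distance at least $2^{-n}$.
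* **(F3)** [DRSV2] We have $\sqrt{t_n}\,4^nw_n\,dx\to\sqrt{2/\pi}\,M'$ in probability.
* **(F4)** [W1, Theorem 1.2] For each square $Q$, the quantity $s\,\mathbb P(M'(Q)>s)$ has a positive finite limit as $s\to\infty$.

Let $a_n(x)$ be the total $\nu$-mass of the partners of the level $n$ square containing $x$. Define the finite measure $\mathbf Q(d\omega,dx)=\mathbb P(d\omega)\,\nu(dx)$, and put $\hat f_n=f_n^{\beta+1}$. Constants may depend on $\beta$ and $\Lambda$.

**Lemma 2.4.** *Let $n\ge1$, $h,h_i\ge1$ and $0=n_0<n_1<\dots<n_j$. Then*
$$\mathbf Q(R_{n_i}\le h_i,\ 1\le i\le j)\le C_j\prod_{i=1}^j\frac{h_i^3}{(n_i-n_{i-1})^{3/2}},\qquad \mathbb E[\hat f_n(x);R_n(x)\le h]\le \frac{Ch^3}{n^{3/2}},\tag{2.1}$$
$$\mathbf Q[a_n;R_n>h]\le Ce^{-h},\qquad \mathbb E[\hat f_n(x)a_n(x);R_n(x)>h]\le Ce^{-h}.\tag{2.2}$$
*Moreover, the $r$-neighbourhood of the grid of level $n$ has $\mathbf Q$-measure at most $C2^nr$.*

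*Proof.* Estimate (2.1) follows from (F1), since the transition density of three-dimensional Brownian motion is at most $t^{-3/2}$. The last claim holds because $\nu$ has intensity $\beta\,dx$.

Given $\mathcal F_n$, the restrictions of $\nu$ to two partners of level $n$ are independent, with mean $f_n^\beta dx$. So for (2.2) it suffices to show that
$$\mathbb E[\hat f_n(x)\hat f_n(y);R_n(x)>h]\le C4^ne^{-h}\quad\text{when }|x-y|\le6\cdot2^{-n}.$$
Put $\Delta=R_n(y)-R_n(x)$. On the event $\{R_n(x)>h\}$,
$$\hat f_n(x)\hat f_n(y)\le C4^ne^{-h}e^{3|\Delta|}\cdot4^nw_n(x).$$
Under the probability density $4^nw_n(x)$, the variable $\Delta$ is Gaussian with bounded mean and variance. ∎

## 3 Resonances

### 3.1 Definition and statement

Fix a disc $V\Subset D$ and an energy $E>0$. In this section $G=G_V$.

For a square $Q\Subset V$, let $H_Q$ be the operator on $L^2(Q,\mu)$ associated with the trace form [FOT, Section 6.2]
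$$\psi\mapsto\inf\{\mathcal E(v,v):v\in H_0^1(V),\ v=\psi\ \ \mu\text{-a.e. on }Q\}.$$
If $\psi\in\operatorname{Dom}(H_Q)$ is identified with its minimising extension, then
$$\mathcal E(\psi,v)=\int_Q(H_Q\psi)\,v\,d\mu\qquad\text{for all }v\in H_0^1(V)\cap L^2(Q,\mu).\tag{3.1}$$
Let $\sigma_Q$ be the spectral measure of the constant function $1$ for $H_Q$. Its total mass is $\mu(Q)$.

**Definition 3.1.** A square $Q\Subset V$ of level $N$ is *$(K,A)$-resonant* if

* **(R1)** $\sigma_Q(\{\lambda:|\log(\lambda/E)|<\delta\})>\delta^2/K^2$ for some $\delta\in[N^{-2},1]$;
* **(R2)** $\int_{V\setminus Q}G(x_Q,y)^2\,\mu(dy)\le A$;
* **(R3)** $\int_{V\setminus Q}\int_Q\big(G(z,y)-G(x_Q,y)\big)^2\mu(dz)\,\mu(dy)\le N^{-6}$.

Call the pair $(\mu|_V,E)$ *good* if the following holds. For every $\kappa>0$ there is $A<\infty$ such that each finite union $P\Subset V$ of dyadic squares with $\mu(P)\ge\kappa$ contains, for some $K$, $(K,A)$-resonant squares of arbitrarily high level.

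This is a Borel condition on $(\mu|_V,E)$. Indeed, the quadratic form of a resolvent at a negative point is a supremum over countably many smooth test functions, so spectral measures depend measurably on the speed measure.

**Proposition 3.2.** *For fixed $V$ and $E$, the pair $(\mu|_V,E)$ is almost surely good.*

By Lemma 2.3 we may take $\mu=M'$ and $V\subset\Lambda$ in the proof.

### 3.2 Preliminary estimates

**Lemma 3.3.** *Let $\tau$ be a measure on $\mathbb R$, and let $L\ge 1$, $K>0$, $\delta_0\in(0,\frac14)$. Let $\Gamma$ be the set of $y\in(-L-1,L+1)$ such that $\tau((y-\delta,y+\delta))>\delta^2/K^2$ for some $\delta\in[\delta_0,1]$. If $|\Gamma|<\frac12$, then*
$$K^2\,\tau([-L,L])\le|\Gamma|^2+CL\delta_0 .$$

*Proof.* The set $\Gamma$ is open. A component $J$ that meets $[-L,L]$ has its endpoints in $(-L-1,L+1)\setminus\Gamma$. So $\tau(J)\le|J|^2/K^2$ whenever $|J|\ge\delta_0$. The rest of $[-L,L]$ is covered by $O(L/\delta_0)$ intervals of radius $2\delta_0$ centred in $(-L-1,L+1)\setminus\Gamma$. Each of them has mass at most $4\delta_0^2/K^2$. ∎

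We next control the weights $w_n$ on small squares. Fix an integer $b\ge0$, let $N>2b$, and put $n=N-b$ and $r=2^{-N}$. Define on $\Lambda$
$$\pi(dx)=\sqrt N\,4^nw_n(x)\,\mathbf 1_{\{\min_{s\le t_n}R_s(x)>-\beta\}}\,dx,\qquad \Xi=C_0\,\frac{r|\partial_1w_n|+r|\partial_2w_n|+r^2|\partial_1\partial_2w_n|}{w_n}.$$
Since $k$ is radial, $\nabla X_n(x)$ and $\partial_1\partial_2X_n(x)$ are independent of the path $R_\cdot(x)$. Girsanov's theorem and the reflection principle then give
$$\mathbb E\,\pi(\Lambda)\le C,\qquad\mathbb E\int\Xi^2\,d\pi\le C4^{-b},\tag{3.2}$$
with $C$ independent of $b$ and $N$.

Let $Q$ be a square of level $N$ on which $R$ stays above $-\beta$ up to time $t_n$. Apply the fundamental theorem of calculus in each coordinate. For a suitable absolute constant $C_0$, this gives
$$\big|w_n(x)-4^bN^{-1/2}\pi(Q)\big|\le4^bN^{-1/2}\int_Q\Xi\,d\pi\qquad(x\in Q).\tag{3.3}$$
By (F2) and (F4), for all $s>0$,
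$$c_b\min(1,1/s)\le\mathbb P(\widetilde M_n(Q)>s)\le C_b/s.\tag{3.4}$$
Taking $b=0$ in (3.2)–(3.4), we obtain for all $j\ge1$ and $s>0$
$$\mathbb E\big[\#\{Q\subset\Lambda\text{ of level }j:M'(Q)>s\};\,\Omega_\beta\big]\le\frac C{s\sqrt j}.\tag{3.5}$$

### 3.3 Proof of Proposition 3.2

Fix $\beta,\kappa,\eta>0$ and a finite family $\mathcal P$ of sets $P$ as in the definition of a good pair. We argue on $\Omega_\beta$ and consider only those $P\in\mathcal P$ with $\mu(P)\ge\kappa$. The constants below do not depend on $N$, $K$ or $\mathcal P$. The level $N$ is chosen last, and is large.

**Step 1: there are many heavy squares.** Call a square $Q$ of level $N$ *heavy* if $\mu(Q)>1/N$. By (3.3) and (3.4), the conditional mean given $\mathcal F_n$ of the number of heavy squares in $P$ is at least
$$c_b\sum_{Q\subset P}\min\big(1,N\inf_Qw_n\big)\ \ge\ c_b4^b\sqrt N\,\Big(\pi(P)-\int\Xi\,d\pi-\pi(w_n>1/N)\Big).$$
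By (F3), $\pi(P)\to c_0\mu(P)$ in probability, where $c_0>0$ is an absolute constant. By (2.1), $\mathbb E\,\pi(w_n>1/N)\to0$. By (3.2), we can fix $b$ so that $\mathbb P(\int\Xi\,d\pi>c_0\kappa/4)\le\eta$.

Given $\mathcal F_n$, each square is independent of all but boundedly many others. So the conditional variance is at most a constant times the conditional mean. Outside an event of probability $\eta+o(1)$, every $P$ therefore contains at least $c_1\sqrt N$ heavy squares.

**Step 2: many heavy squares have spectrum of order one.** Constants belong to the Cameron–Martin space of the fine field restricted to $Q$. Hence
$$\widetilde M_n|_Q=e^{\xi_Q}M_Q^\circ,$$
where $\xi_Q$ and $M_Q^\circ$ are independent functions of the fine field on $Q$. The variable $\xi_Q$ is a nondegenerate centred Gaussian whose law depends only on $b$. By (3.4), $\mathbb P(M_Q^\circ(Q)>s)\le2C_b/s$.

For $i\ge i_0$, put $s_i=2^{-5i/4}/N$. Let $S$ be the union, over $i\ge i_0$, of the squares of level $2^iN$ with mass larger than $s_i$. We discard three kinds of heavy squares.

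* Those with $\mu(Q)>A_1/N$. By (3.5), their mean number is at most $C\sqrt N/A_1$.
* Those with $|\xi_Q|>A_1$. By (3.2) and (3.3), their mean number is at most $C\sqrt N\,\mathbb E[e^{\xi_Q};|\xi_Q|>A_1]$.
* Those with $\mu(Q)\le A_1/N$ and $\mu(Q\cap S)>1/(2N)$. Integrating (3.5) between $s_i$ and $A_1/N$, we see that their mean number is at most $C\sqrt N\sum_{i\ge i_0}2^{-i/2}(i+\log A_1)$.

Choose $A_1$ large, and then $i_0$. Outside an event of probability $\eta$, at most $c_1\sqrt N/2$ squares are discarded.

Let $Q\subset P$ be a remaining heavy square, with mass $m\in[1/N,A_1/N]$, and put $T=Q\setminus S$. Then $\mu(T)\ge m/2$, and for every $y$
$$\int_TG(y,z)\,\mu(dz)\le C\sum_{j\ge0}\mu\big(T\cap B(y,2^{-j})\big)+Cm\le C\Big(2^{i_0}A_1+\sum_{i\ge i_0}2^iNs_i\Big)\le C.$$
Thus $\langle\mathbf 1_T,H_Q^{-1}\mathbf 1_T\rangle\le Cm$. For $\Pi=\mathbf 1_{[0,1/L)}(H_Q)$ this gives $\|\Pi\mathbf 1_T\|^2\le Cm/L$. Since
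$$m/2\le\langle1,\mathbf 1_T\rangle\le\sqrt m\,\big(\|\Pi\mathbf 1_T\|+\|(I-\Pi)1\|\big),$$
we get $\sigma_Q([1/L,\infty))\ge m/16$ for large $L$.

On the other hand, $\int\lambda\,d\sigma_Q$ is at most the capacity of $Q$ in $V$, which is at most $C/N$. So $\sigma_Q([1/L,L])\ge m/20$ for a large constant $L$.

Let $\sigma_Q^\circ$ be defined like $\sigma_Q$, but for the measure $e^{-\xi_Q}\mu|_Q=w_nM_Q^\circ$. Multiplying the measure by $e^\xi$ multiplies the operator by $e^{-\xi}$ and the mass of the spectral measure by $e^\xi$. Call a square $Q\Subset V$ of level $N$ a *candidate* if
$$\sigma_Q^\circ([1/C_1,C_1])\ge\frac1{C_1N}.$$
For a large constant $C_1$, every remaining heavy square is a candidate. Being a candidate does not depend on $\xi_Q$.

**Step 3: tuning to the energy $E$.** Let $Q$ be a candidate and let $K\ge1$. Apply Lemma 3.3 to the image of $\sigma_Q^\circ$ under $\log$, with $\delta_0=N^{-2}$ and with $K$ replaced by a small constant times $K$. We find that (R1) holds for a set of values of $\xi_Q$ in a fixed bounded interval, and that this set has Lebesgue measure at least $cKN^{-1/2}$.

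Choose a subset $J_Q$ of it, measurably in $(\mathcal F_n,M_Q^\circ)$, whose Gaussian measure is exactly $p=c_2KN^{-1/2}$. Call $Q$ *tuned* if it is a candidate and $\xi_Q\in J_Q$. A tuned square satisfies (R1) and has mass at least $c/N$.

Split the squares of level $N$ into $(2^b+1)^2$ classes, so that squares of the same class are at distance at least $2^{-n}$. Condition on $\mathcal F_n$ and on the measures $M_Q^\circ$ of one class. The candidates of that class are then tuned independently, each with probability $p$.

By Steps 1 and 2, each $P$ contains at least $c\sqrt N$ candidates from some class. We apply Chebyshev's inequality to each class and each $P$. Outside a further event of probability $C|\mathcal P|/K$, every $P$ contains at least $c_3K$ tuned squares.

**Step 4: the distant surroundings.** Call $x$ *exposed* if $a_j(x)>j^{-4}$ for some $j\in[j_0,n]$. This depends only on the square of level $N$ containing $x$.

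The variable $a_j(x)$ is independent of the increments of $R_\cdot(x)$ after time $t_j$. Integrating these increments out and using the reflection principle, we get
$$\mathbb E\,\pi(a_j>j^{-4})\le\frac{C\sqrt N}{\sqrt{n-j+1}}\int_\Lambda\mathbb E[\hat f_j(x);a_j(x)>j^{-4}]\,dx\le\frac{C\sqrt N}{\sqrt{n-j+1}}\cdot\frac{\log^3j}{j^{3/2}}.$$
The second inequality is Lemma 2.4 with $h=6\log j$. Summing over $j$ gives $\mathbb E\,\pi(\text{exposed})\le Cj_0^{-1/3}+o(1)$.

Given $\mathcal F_n$, the events "$Q$ is tuned" and "$Q$ is exposed" are independent, because they involve the fine field on sets at distance at least $2^{-n}$. The first has conditional probability at most $CpN\sup_Qw_n$. By (3.3), (3.2) and the Cauchy–Schwarz inequality,
$$\mathbb E[\#\{\text{tuned and exposed squares}\};\Omega_\beta]\le CK\,\mathbb E\int_{\text{exposed}}(1+\Xi)\,d\pi\le CK\big(j_0^{-1/3}+o(1)\big)^{1/2}.$$
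Fix $j_0$, independently of $K$, so that this is at most $\eta c_3K$. Outside a further event of probability $\eta$, every $P$ contains a tuned square that is not exposed.

**Step 5: the close surroundings.** Put $\ell=\log^2N$. Consider the points $z$ that lie within $2^{-N-\ell+3}$ of the grid of level $N$, or that satisfy $a_j(z)>N^{-13}$ for some $j$ with $|j-N|\le\ell+4$. By Lemma 2.4 with $h=\ell$, they have $\mathbf Q$-measure
$$O\big(2^{-\ell}+\ell^4N^{-3/2}+\ell N^{13}e^{-\ell}\big)=o(1/N).$$
With probability $1-o(1)$, every tuned square $Q$ therefore contains a point outside this set. It follows that
$$\mu(\hat Q\setminus Q)\le N^{-12},$$
where $\hat Q$ is the $2^{-N+\ell}$-neighbourhood of $Q$ in $V$.

If in addition $Q$ is not exposed, then
$$\int_{V\setminus Q}G(x_Q,y)^2\mu(dy)\le CN^{-10}+C\sum_{j\le n}(1+|j|)^2a_j(x_Q)\le A:=C\big(1+j_0^2\,\nu(\Lambda)\big).$$
This is (R2). For (R3) with $Q\subset P$, we split the integral into three parts.

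* If $y\notin\hat Q$, the integrand is $O(4^{-\ell})$.
* The pairs with $y\in\hat Q\setminus Q$ and $|y-z|\ge2^{-N-\ell}$ contribute $O(N^{-10})$.
* The other pairs contribute at most $C\nu(\Lambda)\sum_{j>N+\ell}j^2\,\nu(\mathcal G_j)$, where $\mathcal G_j$ is the $6\cdot2^{-j}$-neighbourhood of the grid of level $N$. This sum does not depend on $Q$ and has mean $O(N^22^{-\ell})$.

So (R3) holds for all these squares with probability $1-o(1)$.

**Conclusion.** With probability at least $\mathbb P(\Omega_\beta)-3\eta-C|\mathcal P|/K-o(1)$, every $P\in\mathcal P$ with $\mu(P)\ge\kappa$ contains a $(K,A)$-resonant square of level $N$. The same bound holds for the event that this happens for infinitely many $N$.

The random number $A$ does not depend on $N$, $K$ or $\mathcal P$. Let $K\to\infty$, and then let $\mathcal P$ increase to the countable family of all admissible sets. Finally let $\eta\to0$, $\beta\to\infty$ and $\kappa\to0$. ∎

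### 3.4 The local equation has no solution

Almost surely, $\mu$ has no atoms and charges neither polar sets nor dyadic lines. On this event the next statement is deterministic.

**Proposition 3.4.** *Suppose that $(\mu|_V,E)$ is good. Let $u\in H^1(V)\cap L^2(V,\mu)$ satisfy*
$$\mathcal E(u,v)=E\int uv\,d\mu\qquad\text{for all }v\in H_0^1(V)\cap L^2(\mu).\tag{3.6}$$
*Then $u=0$ $\mu$-almost everywhere in $V$.*

*Proof.* Write $u=h+u_0$, with $h$ harmonic and $u_0\in H_0^1(V)$. Whenever $G(x,\cdot)\in L^2(\mu)$, put
$$\bar u(x)=h(x)+E\int G(x,y)u(y)\,\mu(dy).$$

Let $Q$ be $(K,A)$-resonant of level $N$, and let $I$ be the interval of energies given by (R1). Set
$$f=\frac{\mathbf 1_I(H_Q)1}{\sigma_Q(I)},\qquad\psi=H_Q^{-1}f.$$
By the spectral theorem,
$$\int_Qf\,d\mu=1,\qquad\|f\|\le K/\delta\le KN^2,\qquad\|f-E\psi\|_{L^2(Q,\mu)}\le2K.$$
By (3.1), $\psi(y)=\int_QG(z,y)f(z)\,\mu(dz)$ outside $\overline Q$. Hence (R3) gives
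$$\|\psi-G(x_Q,\cdot)\|_{L^2(V\setminus Q,\mu)}\le K/N .$$
By (R2), $\psi\in L^2(V,\mu)$, so we may take $v=\psi$ in (3.6). Since $\mathcal E(u,\psi)=\int_Qfu_0\,d\mu$, we obtain
$$\int_Qfh\,d\mu+E\int_{V\setminus Q}u\psi\,d\mu=\int_Qu\,(f-E\psi)\,d\mu.\tag{3.7}$$

Now take a sequence of such squares, with $K$ and $A$ fixed, $N\to\infty$ and $x_Q\to x\in V$. The right side of (3.7) is at most $2K\|u\|_{L^2(Q,\mu)}$ in absolute value, and this tends to $0$. The first term on the left is $h(x_Q)+O(2^{-N}N^2)$. The functions $\mathbf 1_{V\setminus Q}G(x_Q,\cdot)$ are bounded in $L^2(\mu)$ and converge almost everywhere, hence weakly, to $G(x,\cdot)$. Therefore
$$\|G(x,\cdot)\|^2\le A\qquad\text{and}\qquad\bar u(x)=0.$$

Let $Z_A$ be the closure in $V$ of the set of such limit points $x$, over all $K$. The same weak convergence argument extends both conclusions to $Z_A$. Since the pair is good, for each $\kappa>0$ there is $A$ with $\mu(V\setminus Z_A)\le\kappa$.

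It remains to see that $u=\bar u$ almost everywhere on $Z_A$. Let $\phi$ be bounded and supported in a compact subset of $Z_A$. The potential $v=G(\phi\mu)$ belongs to $H_0^1(V)\cap L^2(\mu)$. Inserting it in (3.6) gives $\int(u-\bar u)\phi\,d\mu=0$. ∎

## 4 The spectrum and the eigenvalues

### 4.1 There is no gap

*Proof of Theorem 2.1, item 1.* Let $V$ and $V'$ be disjoint discs, relatively compact in $D$. Put $u_z=(H-z)^{-1}\mathbf 1_{V'}$. Almost surely, $(\mu|_V,E)$ is good for all rational $E>0$.

Suppose that an open interval of $(0,\infty)$ lies in the resolvent set. For rational $E$ in this interval, $u_E$ solves (3.6), so it vanishes on $V$. The resolvent set is connected and $z\mapsto u_z$ is analytic. Hence $u_{-1}$ vanishes on $V$.

However, $F$ is finite and strictly increasing, and $D$ is connected. So for quasi-every $x$,
$$u_{-1}(x)=\mathbb E_x\int_0^{\tau_D}e^{-F(t)}\mathbf 1_{V'}(B_t)\,dF(t)>0.$$
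This is a contradiction. ∎

### 4.2 There is no eigenvalue

Let $\varphi\in C_c^\infty(D)$ with $0\le\varphi\le1$. For $|s|\le\frac12$, put $\mu_s=(1+s\varphi)\mu$. The corresponding operator on $L^2(\mu_s)$ is $H_s=(1+s\varphi)^{-1}H$.

**Lemma 4.1.** *Let $\mathcal N\subset(0,\infty)$ be a Borel set of Lebesgue measure zero. For almost every $s$, the projection $\mathbf 1_{\mathcal N}(H_s)$ vanishes on $\varphi^{1/2}L^2(\mu)$.*

*Proof.* Take $w\in L^2(\mu)$ and $z$ with $\operatorname{Re}z>0$ and $\operatorname{Im}z>0$. Put
$$\Phi(s)=\big\langle\varphi^{1/2}w,\,(H-z(1+s\varphi))^{-1}\varphi^{1/2}w\big\rangle_\mu .$$
On the half-disc $\{|s|\le\frac12,\ \operatorname{Im}s\ge0\}$ we have
$$\operatorname{Im}\big(z(1+s\varphi)\big)\ge\tfrac12\operatorname{Im}z+\varphi\operatorname{Re}z\operatorname{Im}s.$$
So $\Phi$ is analytic there, and $|\Phi(s)|\le\|w\|^2/(\operatorname{Re}z\operatorname{Im}s)$. On the semicircle, $|\frac14-s^2|=\operatorname{Im}s$. Cauchy's theorem then yields
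$$\Big|\int_{-1/2}^{1/2}\big(\tfrac14-s^2\big)\Phi(s)\,ds\Big|\le\frac{\pi\|w\|^2}{2\operatorname{Re}z}.$$

For real $s$, $\Phi(s)$ is the Stieltjes transform of the spectral measure of $\varphi^{1/2}w/(1+s\varphi)$ for $H_s$. The weighted average of these measures is thus absolutely continuous on $(0,\infty)$. We conclude by letting $w$ range over a countable dense set. ∎

*Proof of Theorem 2.1, item 2.* A function of zero energy is constant, and no nonzero constant lies in the form domain. For $D=\mathbb R^2$ this is because $\mu(\mathbb R^2)=\infty$, by stationarity. So $0$ is not an eigenvalue.

Fix a disc $V\Subset D$ and a function $\varphi$ as above that vanishes on $V$. Let $\mathcal N$ be the set of $E>0$ such that $(\mu|_V,E)$ is not good. By Proposition 3.2 and Fubini's theorem, $\mathcal N$ is almost surely Lebesgue null. It is unchanged when $\mu$ is replaced by $\mu_s$.

By Lemma 4.1 and Fubini's theorem, there is a deterministic $s$ such that $\mathbf 1_{\mathcal N}(H_s)\varphi^{1/2}=0$ almost surely. The laws of $\mu_s$ and $\mu$ are equivalent by Lemma 2.3. Hence $\mathbf 1_{\mathcal N}(H)\varphi^{1/2}=0$ almost surely.

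Let $u$ be an eigenfunction with eigenvalue $E>0$. If $E\in\mathcal N$, then $\varphi u=0$. If $E\notin\mathcal N$, then $u=0$ on $V$ by Proposition 3.4.

This alternative holds almost surely for any countable family of pairs $(V,\varphi)$ at once. Since $\mu$ has no atoms, a nonzero $u$ is nonzero on each of two rational discs with disjoint closures. This contradicts the alternative. ∎

## 5 Absence of absolutely continuous spectrum

In this section $D$ is bounded, and $G$ is the integral operator with kernel $G_D$ with respect to $\mu|_D$. We cut $D$ into pieces on which $G$ is compact, at a cost that is finite in trace norm.

### 5.1 The cost of a cut

For a finite measure $\omega$ with bounded support and a Borel set $U$, define
$$\mathcal C_\omega(U)=\sum_n(1+|n|)\sum_{Q\sim Q'\text{ of level }n}\sqrt{\omega(Q\cap U)\,\omega(Q'\setminus U)}.$$
This quantity is increasing in $\omega$, subadditive in $U$, and invariant under $U\mapsto U^c$. Only finitely many negative levels contribute.

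**Lemma 5.1.** *We have $\|\mathbf 1_UG\mathbf 1_{U^c}\|_{\mathrm{tr}}\le C\,\mathcal C_{\mu|_D}(U)$.*

*Proof.* Let $p^D$ be the killed Brownian heat kernel. Then
$$G_D(x,y)=\int_0^\infty\int_Dp^D_{t/2}(x,z)\,p^D_{t/2}(z,y)\,dz\,dt$$
is an integral of kernels of rank one. Let $S\subset Q$ and $S'\subset Q'$ be subsets of $D$, where $Q\sim Q'$ have side $r=2^{-n}$. Then
$$\|\mathbf 1_SG\mathbf 1_{S'}\|_{\mathrm{tr}}\le\sqrt{\mu(S)\mu(S')}\int_0^\infty\int_D\sup_Sp^D_{t/2}(\cdot,z)\,\sup_{S'}p^D_{t/2}(z,\cdot)\,dz\,dt .$$
For $t\le1$, the Gaussian bound shows that the inner integral is at most $Ct^{-2}(t+r^2)e^{-r^2/4t}$. For $t\ge1$ it decays exponentially. So the double integral is at most $C(1+|n|)$, and we sum over partners. ∎

### 5.2 A cut on three scales

We want to remove all small squares of abnormally large mass. The difficulty is that such a square may lie inside a slightly coarser cluster of mass, and separating the two is expensive. Wherever such a cluster is present, we postpone the cut to a much finer level. Two postponements are enough.

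**Proposition 5.2.** *For $q=2^i$, $i\ge2$, there are random Borel sets $U_q\subset\Lambda$ with the following properties. The set $U_q$ contains every square of level $q^{32}$ whose $\nu$-mass exceeds $e^{-\log^2q}$, and almost surely*
$$\sum_q\big(\nu(U_q)+\mathcal C_\nu(U_q)\big)<\infty .$$

*Proof.* Put $\ell=\log^2q$ and
$$L_1=q^9,\qquad L_2=q^{19},\qquad L_3=q^{32}.$$
We write $\lesssim$ for inequalities that hold up to a constant times a power of $\ell$.

Let $S_j$ be the union of the squares of level $L_j$ with mass larger than $e^{-\ell}$. Then $S_3\subset S_2\subset S_1$. Call a pair of partners *massive* if both masses exceed $e^{-10\ell}$. Let $\Gamma_n$ be the union of the squares in massive pairs of level $n$. Define
$$W_1=\bigcup_{q^4<n\le L_1}\Gamma_n,\qquad W_2=W_1\cap\bigcup_{q^{13}<n\le L_2}\Gamma_n,$$
$$U=U_q=(S_1\setminus W_1)\ \cup\ \big((S_2\cap W_1)\setminus W_2\big)\ \cup\ (S_3\cap W_2).$$
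Then
$$S_3\subset U\subset S_1,\qquad U\cap W_1\subset S_2,\qquad U\cap W_2\subset S_3.\tag{5.1}$$

**Step 1: reduction to the Bessel process.** Put $h_n=11\ell+4\log(n+1)$, and say that $x$ *dips at* $n$ if $R_n(x)\le h_n$. By (2.2), outside a set of $\mathbf Q$-measure $Ce^{-\ell}$, the inequality $a_n(x)>e^{-10\ell}(n+1)^{-2}$ forces a dip at $n$, for every $n\ge1$.

Outside this set, points of $\Gamma_n$ dip at $n$. Since $\nu$ has no atoms, points of $S_j$ dip at some $n>L_j$. We can therefore bound $\mathbf Q$-measures using (2.1), and the error $Ce^{-\ell}$ is absorbed in all the bounds below. In particular,
$$\mathbf Q(U)\lesssim q^{-9/2}.$$
The levels $n\le0$ contribute at most $C\sqrt{\nu(U)\nu(\Lambda)}$ to $\mathcal C_\nu(U)$, which is summable in $q$.

**Step 2: negligible pairs.** Consider first the pairs of level $n>L_j+\ell$ whose two squares lie in different squares of level $L_j$. They are within $6\cdot2^{-n}$ of the grid of level $L_j$. By Lemma 2.4, their total contribution has mean $O(L_32^{-\ell})$.

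Discard these pairs for $j=1,2,3$, and discard the pairs that contribute zero. The set $U$ is a union of squares of level $L_3$. Outside $W_j$, for $j=1,2$, it is a union of squares of level $L_j$. Hence a remaining pair $(Q,Q')$ of level $n$ satisfies:

* $n\le L_3+\ell$;
* $Q\cup Q'\subset W_1$ if $n>L_1+\ell$;
* $Q\cup Q'\subset W_2$ if $n>L_2+\ell$.

By (5.1), $Q$ meets $S_j$ for the smallest $j$ such that $n\le L_j+\ell$. So at most $C4^\ell e^\ell\nu(\Lambda)$ pairs remain at each level. Those that are not massive contribute in total at most $CL_3^2e^{-2\ell}\nu(\Lambda)^{3/2}$, which is summable in $q$.

**Step 3: massive pairs.** Let $Z_n\subset\Gamma_n$ be the union of the squares in the remaining massive pairs of level $n$. By the Cauchy–Schwarz inequality, the mean contribution of level $n$ is at most
$$Cn\sqrt{\mathbf Q(Z_n)\,\mathbf Q(Z_n\cap U)}.\tag{5.2}$$
For the $O(\ell)$ levels with $L_j<n\le L_j+\ell$, we use $\mathbf Q(\Gamma_n)\lesssim n^{-3/2}$. Their total contribution is $\lesssim q^{-9/2}$.

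For the other levels, (2.1) and (5.1) give the table below, in which
$$\mathbf Q(Z_n)\lesssim\alpha\,n^{-3/2},\qquad\mathbf Q(Z_n\cap U)\lesssim\alpha\rho\,n^{-3/2}.$$
The factor $\alpha$ accounts for the earlier dips required by $W_1$ or $W_2$. The factor $\rho$ accounts for the later dip required by $S_j$. The bound (5.2) is then $\lesssim\alpha\sqrt{\rho/n}$.

| levels | $Z_n$ lies in | $Z_n\cap U$ lies in | $\alpha$ | $\rho$ | sum of (5.2) |
|---|---|---|---|---|---|
| $1\le n\le q^4$ | $\Gamma_n$ | $S_1$ | $1$ | $q^{-9/2}$ | $q^{2-9/4}$ |
| $q^4<n\le2L_1$ | $\Gamma_n\cap W_1$ | $S_2$ | $1$ | $q^{-19/2}$ | $q^{9/2-19/4}$ |
| $2L_1<n\le q^{13}$ | $\Gamma_n\cap W_1$ | $S_2$ | $q^{-2}$ | $q^{-19/2}$ | $q^{-2+13/2-19/4}$ |
| $q^{13}<n\le2L_2$ | $\Gamma_n\cap W_2$ | $S_3$ | $q^{-2}$ | $q^{-16}$ | $q^{-2+19/2-8}$ |
| $2L_2<n\le L_3$ | $\Gamma_n\cap W_2$ | $S_3$ | $q^{-2-13/2}$ | $(L_3-n+1)^{-1/2}$ | $q^{-17/2+8}$ |

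Every entry of the last column is at most $q^{-1/4}$. This is summable over $q=2^i$, even after multiplication by a power of $\ell$. ∎

**Corollary 5.3.** *Almost surely, for every $\epsilon>0$ there is a Borel set $Y\subset D$ such that*
$$\mu(D\setminus Y)\le\epsilon,\qquad\mathcal C_{\mu|_D}(Y)\le\epsilon,\qquad\sup_x\int_Y\log_+^2\frac1{|x-y|}\,\mu(dy)<\infty.$$

*Proof.* For the measure $\nu$, take $Y=\Lambda\setminus\bigcup_{q\ge q_0}U_q$ with $q_0$ large. The first two properties follow from Proposition 5.2. The third follows from the bound $\nu(Y\cap B(x,2^{-n}))\le9e^{-c\log^2n}$, which holds for large $n$ uniformly in $x$.

The existence of such sets is preserved when the measure is restricted. By (F1) and Lemma 2.3, they therefore exist for $\mu$ on every $V\Subset D_0$. This settles cases (b) and (c).

In case (a) we must also remove a boundary layer $\partial_\delta=\{\operatorname{dist}(\cdot,\partial D_0)\le\delta\}$. A given pair of level $n$ contributes to $\mathcal C_\mu(\partial_\delta)$ only for $\delta$ in an interval of length $C2^{-n}$. So the average of $\mathcal C_\mu(\partial_\delta)$ over $\delta\in[r,2r]$ is at most
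$$C\sum_n(1+|n|)\min(1,2^{-n}/r)\sqrt{\mu(\partial_{2r})\mu(D_0)}\le C\log^2(1/r)\sqrt{\mu(\partial_{2r})\mu(D_0)}.$$
By Lemma 2.3, this tends to $0$ almost surely along dyadic $r$. Choose $\delta$ so that the layer has small mass and small cost. Then intersect its complement with a set $Y$ constructed on some $V\Subset D_0$ that contains this complement. ∎

### 5.3 Proof of Theorem 2.1, item 3

Let $Y_j$ be given by Corollary 5.3 with $\epsilon=2^{-j}$. Put $D_j=Y_j\setminus\bigcup_{i<j}Y_i$. These sets partition $D$ up to a $\mu$-null set.

Each $G\mathbf 1_{D_j}$ is a Hilbert–Schmidt operator. Hence
$$G_0=\bigoplus_j\mathbf 1_{D_j}G\mathbf 1_{D_j}$$
is self-adjoint with pure point spectrum. The algebraic sum $\mathcal D$ of the spaces $L^2(D_j,\mu)$ is a core for it.

The off-diagonal part of $G$ is
$$T=\sum_j\big(\mathbf 1_{D_j}G\mathbf 1_{(D_1\cup\dots\cup D_j)^c}+\text{adjoint}\big).$$
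By Lemma 5.1, the $j$-th term has trace norm at most $2\|\mathbf 1_{Y_j}G\mathbf 1_{Y_j^c}\|_{\mathrm{tr}}\le C2^{-j}$. So $T$ is trace class.

For $f\in\mathcal D$, the measure $|f|\mu$ has finite energy. Thus $Gf\in H_0^1(D)\cap L^2(\mu)$, and $\mathcal E(Gf,v)=\int fv\,d\mu$ for all $v$ in the form domain. In other words, $H^{-1}f=Gf=(G_0+T)f$.

Since $\mathcal D$ is a core for $G_0+T$ and $H^{-1}$ is self-adjoint, we conclude that
$$H^{-1}=G_0+T.$$
By the Kato–Rosenblum theorem [Ka, Theorem X.4.4], self-adjoint operators that differ by a trace class operator have unitarily equivalent absolutely continuous parts. So $H^{-1}$, and hence $H$, has no absolutely continuous spectrum. ∎

## 6 The starting points

*Proof of Theorem 2.2.* Traps lie in the exceptional set of $F$, which is polar. Put
$$\phi_t(x)=\mathbb E_x\big[\exp(-F(]0,t\wedge\tau_D]))\big].$$
If $]0,t\wedge\tau_D]$ is replaced by $]s,t\wedge\tau_D]$ with $s>0$, the Markov property at time $s$ shows that this expectation is continuous in $x$. So $\phi_t$ is a decreasing limit of continuous functions, and the set $\{\phi_t<0.99\}$ is open.

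We claim that this set is dense. Let $V\Subset D$ be a rational disc so small that $\mathbb P_x(\tau_V>t)\le1/100$ for all $x\in V$. Let $Y$ be a finite union of sets given by Corollary 5.3 for $V$, and put
$$M_Y=\sup_x\int_YG_V(x,y)\,\mu(dy)<\infty.$$
Schur's test gives $\int_Yv^2\,d\mu\le M_Y\,\mathcal E(v,v)$ for $v\in H_0^1(V)$. By Theorem 2.1 applied in $V$, there is no spectral gap. Therefore $M_Y\to\infty$ as $Y$ exhausts $V$.

The potential of $\mu|_Y$ is lower semicontinuous, so it exceeds $M_Y/2$ at some non-exceptional point $x$. Under $\mathbb P_x$, the variable $\zeta=\int_0^{\tau_V}\mathbf 1_Y(B_s)\,dF(s)$ has mean at least $M_Y/2$. By Kac's moment formula, its second moment is at most $2M_Y^2$. The Paley–Zygmund inequality gives $\mathbb P_x(\zeta\ge M_Y/4)\ge1/32$. Hence, for large $M_Y$,
$$\phi_t(x)\le1-\Big(\frac1{32}-\frac1{100}\Big)\big(1-e^{-M_Y/4}\big)<0.99.$$
This proves the claim.

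By Baire's theorem, $\bigcap_j\{\phi_{1/j}<0.99\}$ is a dense $G_\delta$. The limit of $F(]0,t])$ as $t\downarrow0$ is either $0$ or $\infty$. At a point of this set, it is $\infty$ with probability at least $0.01$. By Blumenthal's law, it is then $\infty$ almost surely. ∎

## 7 Further remarks

Theorem 4.18 in the arXiv version of [RV] asserts that the clock is finite and continuous from every starting point. Theorem 2.2 shows that this has to be restricted to the complement of a polar set. The argument in [RV] controls the clock from an arbitrary point only on intervals $]s,t]$ with $s>0$. The statements of [RV] that we use concern fixed or quasi-every starting points, and are not affected.

The only spectral input in Theorem 2.2 is the absence of a gap at $0$ in small discs, which can also be obtained from the results of [W2].

We have treated the three fields of Section 2.1, not the whole class of kernels in [RV]. For $D=\mathbb R^2$, our argument does not exclude absolutely continuous spectrum produced at infinity, and we leave that question open.
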